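\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Ot}{\tilde O}

\title{Approximate Multicommodity Flow in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an undirected graph with $m$ edges and $k\approx m$ commodities, the known approximation schemes for maximum concurrent flow take quadratic time. For every fixed $\epsilon>0$, we give a randomized algorithm that finds a $(1+\epsilon)$-approximate flow, in implicit form, and a matching dual solution in time $O((m+k)m^{1-c\epsilon})$, where $c>0$ is an absolute constant. Under the combinatorial clique hypothesis, this is optimal up to the value of $c$ among combinatorial algorithms that return a dual solution: for $k\le m$, their complexity is $m^{1+o(1)}\min\{k,m^{1-\Theta(\epsilon)}\}$. On dense graphs, fast matrix multiplication does better. We obtain time $n^{\omega+o(1)}$ for any number of commodities, and $n^{2+o(1)}$ for up to $n^{0.32}$ commodities.
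\end{abstract}

\section{Introduction}

An instance of maximum concurrent flow consists of an undirected graph $G=(V,E,u)$ with $n$ vertices, $m$ edges and capacities $u$, along with $k$ pairs $(s_i,t_i)$ and demands $d_i$. The task is to route $\lambda d_i$ units between every pair simultaneously, with $\lambda$ as large as possible. Equivalently, we route the full demands by flows $f_1,\dots,f_k$ and minimize the \emph{congestion}
\[
\max_{e\in E}\ \frac1{u(e)}\sum_i|f_i(e)|.
\]
Let $\theta^*$ be the minimum congestion. A \emph{dual solution} consists of edge lengths $\ell\ge0$ and numbers $\pi_i\le\dist_\ell(s_i,t_i)$. Its \emph{value} is
\[
\frac{\sum_i d_i\pi_i}{\sum_e u(e)\ell(e)}.
\]
By linear programming duality, the largest value is $\theta^*$.

\subsection{Related Work}

One family of approximation schemes repeatedly sends flow along shortest paths and lengthens the edges that it uses \cite{GK07,Fle00}. The best bounds in this family are $\Ot(m^2\epsilon^{-2})$, due to Karakostas \cite{Kar08}, and $\Ot((m+k)n\epsilon^{-2})$, due to Madry \cite{Mad10}.

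A second family works with whole single-commodity flows. Kelner, Miller and Peng \cite{KMP12} obtained time $\Ot(m^{4/3}\poly(k,\epsilon^{-1}))$ using quadratically coupled flows. Kelner, Lee, Orecchia and Sidford \cite{KLOS14} improved this to $m^{1+o(1)}k^2\epsilon^{-2}$, and Sherman \cite{She17} to $\Ot(mk\epsilon^{-1})$. Chen, Graur and Sidford \cite{CGS25} extended the last bound to directed graphs, losing a factor $m^{o(1)}$. Kolmogorov \cite{Kol26} gives a recent account of these results.

All of these bounds are at least quadratic on sparse graphs with $k\approx m$. This is unavoidable if every $f_i(e)$ must be written down, but not if the flow may be stored implicitly. Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak \cite{HHLRS24} used implicit flows to reach time $(m+k)^{1+\delta}$. Their approximation factor is a large constant depending on $\delta$. To our knowledge, no subquadratic approximation scheme was known, even for the value $\theta^*$.

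More is known about distances. The oracles of Agarwal and Godfrey \cite{AG13,Aga14} give $(1+\epsilon)$-approximate distances between $m$ pairs in time $m^{2-\Omega(\epsilon)}$. Dalirrooyfard, Jin, Vassilevska Williams and Wein \cite{DJVW22} proved a nearly matching conditional lower bound.

\subsection{Our Work}

We show that flows can be approximated with the same kind of saving as distances. To see the difficulty, take a $3$-regular graph with unit capacities and about $m$ pairs, each at distance $D$. If all balls of radius $\epsilon D$ are small, a local search finds each shortest path in sublinear time. If the balls are large, a sparse set of landmarks comes within $\epsilon D$ of every path, and a detour through a landmark costs little. This is how the distance oracles work.

For flows, the detour is not available, because a landmark can carry only a constant amount of flow. A multiplicative weights algorithm would respond by lengthening the three edges at the landmark, which makes it useless. We would need about $m$ landmarks in total, and would be back at time $m^2$.

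We therefore use landmarks only for directions. A route is built from a bounded number of local searches. Each search ends at a waypoint chosen \emph{uniformly at random} among those that, according to the landmarks, make enough progress. The landmark distances are recomputed rarely, so they may be out of date and the route may turn out to be too long. However, a route is likely to fail only if a large fraction of its options has just disappeared. Options never come back, so this cannot happen often. This leads to our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every fixed $\epsilon\in(0,1)$, a randomized algorithm computes, with high probability, a flow of congestion at most $(1+\epsilon)\theta^*$ and a dual solution of value at least $\theta^*/(1+\epsilon)$ in time
\[
O\big((m+k)\,m^{1-c\epsilon}\big).
\]
The flow consists of $(m+k)m^{o(1)}$ weighted walks, any one of which can be listed in $m^{o(1)}$ time per edge.
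\end{theorem}

One would like time $(m+k)^{1+o(1)}$, or at least a polynomial improvement on $mk$ for every polynomially large $k$. We show that neither is likely for algorithms of this kind. The \emph{combinatorial clique hypothesis} (see \cite{DJVW22}) says that, for fixed $p\ge3$ and $\delta>0$, no algorithm avoiding fast matrix multiplication detects a $p$-clique in a $\nu$-vertex graph in time $O(\nu^{p-\delta})$.

\begin{theorem}\label{thm:lower}
Assume the combinatorial clique hypothesis. Fix $0<\epsilon\le1/208$, $0<a\le1-13\epsilon$ and $\delta>0$. No combinatorial algorithm computes a dual solution of value at least $\theta^*/(1+\epsilon)$ in time $O(m^{1+a-\delta})$ on all instances with at most $m$ edges and at most $m^a$ pairs.
\end{theorem}

Together with the known $\Ot(mk)$ bound, the two theorems place the combinatorial complexity of approximately solving the primal and dual programs at $m^{1+o(1)}\min\{k,m^{1-\Theta(\epsilon)}\}$ for all $k\le m$. The lower bound leaves room for algebraic methods, and on dense graphs these help. Let $\omega(a)$ be the exponent of multiplying an $n\times n^a$ matrix by an $n^a\times n$ matrix.

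\begin{theorem}\label{thm:dense}
Suppose the pairs have at most $n^a$ distinct sources, where $a\le1$. With high probability, a $(1+\epsilon)$-approximation of $\theta^*$ and a flow of congestion at most $(1+\epsilon)\theta^*$ can be computed in time $O(m)+n^{\omega(a)+o(1)}\poly(\epsilon^{-1})$. The flow from any source on any edge can then be read in time $\poly(\epsilon^{-1}\log n)$.
\end{theorem}

For fixed $\epsilon$ and $m=\Theta(n^2)$, this is polynomially faster than the earlier bounds for every $a>0$. It is almost linear for $a\le0.32$ \cite{VXXZ24}. The recently announced bound $\omega\le9/4$ \cite{Ope26} makes it $n^{9/4+o(1)}$ for any number of pairs.

\section{Preliminaries}

Capacities and demands are positive integers bounded by $\poly(m)$. We assume that $G$ is connected, that $s_i\ne t_i$, and that repeated pairs have been merged. We write $\Ball(v,\rho)$ for the set of vertices within distance $\rho$ of $v$.

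In Sections \ref{sec:sample}--\ref{sec:outer}, $B\ge100$ is a sufficiently large fixed integer and $\eta=1/B$. Running times may hide factors that depend on $B$. The constant in an expression $1+O(\eta)$ is always absolute.

\subsection{Reduction to Degree Three}

For Theorem \ref{thm:main} we may assume that the maximum degree is $3$, so that $n=\Theta(m)$. Replace each vertex $v$ by a path with one vertex for each incident edge, give the path edges capacity $\sum_{e\ni v}u(e)$, and put the terminals of $v$ at the first vertex. A flow on simple paths lifts to the new graph with the same congestion, and a flow in the new graph projects back by contraction. To convert a dual solution back, add the total length of the path of $v$ to every original edge at $v$. This preserves $\sum_e u(e)\ell(e)$ and decreases no distance between terminals.

\subsection{Decremental Shortest Paths}

We use the following data structure of Bernstein, Probst Gutenberg and Saranurak. What we call the rank of an edge, they call its steadiness.

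\begin{theorem}[{\cite[Part III]{BGS21}}]\label{thm:bgs}
Fix $\eta'>0$. Consider an undirected graph of size $O(n)$ with a source $o$. Its edges have polynomially bounded positive integer lengths and fixed ranks in $\{0,\dots,O(\log n)\}$. Under edge deletions and length increases, a deterministic structure with total update time $n^{1+o(1)}$ maintains, for each vertex $v$, an estimate $\tilde d(v)$ and an implicit walk from $o$ to $v$. These satisfy:
\begin{enumerate}
\item The estimate and the length of the walk both lie between $\dist(o,v)$ and $(1+\eta')\dist(o,v)$.
\item The walk uses each edge at most $n^{o(1)}$ times.
\item Given $v$ and $j$, the structure lists all occurrences on the walk of edges of rank at most $j$. If there are $z$ of them, this takes time $(z+1)n^{o(1)}$. The walk does not depend on $j$.
\end{enumerate}
\end{theorem}

(Length increases reduce to deletions by keeping $O(\log n)$ copies of each edge with geometrically increasing lengths.)

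\section{Overview of Our Approach}

The algorithm for Theorem \ref{thm:main} has three layers.

\begin{enumerate}
\item The outer layer is the multiplicative weights method of \cite{GK07,Fle00}, with edge loads estimated by sampling as in \cite{BGS21}. It reduces the flow problem to polylogarithmically many calls of a routine \textsc{Exhaust}. Given $D$, this routine supplies walks of length about $D$ until every pair that still needs flow is at distance more than $D$. See Section \ref{sec:outer}.

\item \textsc{Exhaust} works through the radii $r=1,2,4,\dots$. At radius $r$ it deals with all short paths through vertices whose $r$-balls are large, and then discards those vertices. Consequently, local search is cheap at the next radius. See Section \ref{sec:exhaust}.

\item The inner layer samples routes from outdated distance tables. We bound the total failure probability of these routes over all recomputations of the tables. The bound holds for every sequence of length increases, including one caused by our own routing. See Section \ref{sec:sample}.
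\end{enumerate}

We present the layers from the inside out. Sections \ref{sec:dense} and \ref{sec:lower} are independent of them, and prove Theorems \ref{thm:dense} and \ref{thm:lower}.

\section{Sampling Routes from Outdated Distances}\label{sec:sample}

In this section $H$ is a graph with at most $n$ vertices and maximum degree $3$. Its edge lengths are positive integers that only increase. Let $\alpha=\lceil n^{\eta/10}\rceil$, let $r$ be a positive integer, and put $R=Br$. We assume that
\begin{equation}\label{eq:small}
|\Ball(v,r/2)|<\alpha\qquad\text{for every vertex $v$ of $H$.}
\end{equation}
Time is divided into \emph{rounds} $1,\dots,T$. A subscript $\tau$ refers to the lengths at the start of round $\tau$, and $T+1$ refers to the final lengths.

\subsection{Local Search and Distance Estimates}

Let $\loc(x,y)$ be the least length of an $x$--$y$ path that has length at most $R$ once its last edge is dropped. We set $\loc(x,x)=0$, and $\loc(x,y)=\infty$ if there is no such path. This quantity never decreases with time.

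\begin{lemma}\label{lem:local}
Given $x$, all finite values $\loc(x,\cdot)$, with the corresponding paths, can be found in time $\Ot(n^{1/5})$.
\end{lemma}

\begin{proof}
We claim that $|\Ball(x,jr/2)|\le(4\alpha)^j$ for integers $j\ge0$. Take a path from $x$ of length at most $jr/2$. Remove its longest prefix of length at most $r/2$, and one more edge if any remains. The removed part has at most $4\alpha$ possible endpoints, and the rest has length at most $(j-1)r/2$. The claim follows by induction. So Dijkstra's algorithm, stopped at radius $R$, scans at most $(4\alpha)^{2B}=O(n^{1/5})$ vertices.
\end{proof}

A vertex $w$ is an \emph{anchor} in round $\tau$ if $|\Ball_\tau(w,2r)|\ge\alpha$. The set of anchors only shrinks. At the start of each round we greedily choose a maximal set of anchors at pairwise distance more than $4r$, called \emph{centers}, and run Dijkstra's algorithm from each. Their $2r$-balls are disjoint, so there are at most $n/\alpha$ centers. Including the time to identify the anchors, this costs $\Ot(n^2/\alpha)$.

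Assign each anchor $w$ to a center $z_\tau(w)$ within distance $4r$. For an anchor $w$ of round $\tau$ and any vertex $y$, define
\[
\est_\tau(y,w)=\max\Big\{0,\ \max_{\tau'\le\tau}\dist_{\tau'}(y,z_{\tau'}(w))-4r\Big\}.
\]
This can be evaluated in time $O(T)$ and is nondecreasing in $\tau$. By the triangle inequality and the monotonicity of distances,
\begin{equation}\label{eq:est}
\dist_\tau(y,w)-8r\ \le\ \est_\tau(y,w)\ \le\ \dist_\tau(y,w).
\end{equation}

\subsection{Itineraries}

A \emph{state} $(x,b,w)$ consists of a position $x$, a budget $b\le41B^2r$ and a target $w$. It is \emph{live} in round $\tau$ if $w$ is an anchor and $\dist_\tau(x,w)\le b$. The rounds in which a state is live form an initial interval.

A state with $b\le R$ is \emph{final}. From any other live state, a \emph{move} in round $\tau$ is a pair $(y,a)$, where $a\ge R$ is a multiple of $r$ and
\[
\loc_\tau(x,y)\le a,\qquad \est_\tau(y,w)\le b-a+r.
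\]
The move leads to the state $(y,\,b-a+9r,\,w)$. A state has at most $42B^2n$ moves, and its set of moves only shrinks from round to round.

To sample an \emph{itinerary} from a live state, we make uniformly random moves until we reach a final state. Sampling uses only data from the start of the round. We then test the itinerary against the \emph{current} lengths. It \emph{passes} if each of its moves still satisfies $\loc(x,y)\le a$ and its final state still satisfies $\dist(x,w)\le b$. Otherwise it \emph{fails}.

\begin{lemma}\label{lem:itin}
An itinerary from a live state $(x,b,w)$ is well defined, and it can be sampled and tested in time $\Ot(n^{1/5}T)$. If it passes, we obtain an $x$--$w$ walk of current length at most $b/(1-9\eta)$, made of at most $82B+1$ simple paths.
\end{lemma}

\begin{proof}
We first show that a live state with $b>R$ has a move. If $\dist_\tau(x,w)\le R$, then $(w,R)$ is one. Otherwise, let $y$ be the first vertex on a shortest $x$--$w$ path with $\dist_\tau(x,y)>R$, and let $a$ be this distance rounded up to a multiple of $r$. Then $\loc_\tau(x,y)\le a$ and $\est_\tau(y,w)\le b-\dist_\tau(x,y)\le b-a+r$.

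By \eqref{eq:est}, every move leads to a live state. A move lowers the budget by $a-9r\ge(1-9\eta)a\ge R/2$, so there are at most $82B$ moves. Moreover, the values $a$ and the final budget sum to at most $b/(1-9\eta)$. The time bound follows from Lemma \ref{lem:local}.
\end{proof}

\subsection{Bounding the Total Failure Probability}

It is familiar from decremental algorithms that a random choice from a shrinking set rarely has to be replaced; see for example \cite{RZ08}. We use a form of this idea that can be nested and that needs no independence between the sets and our choices.

\begin{lemma}\label{lem:harm}
Let $S_1\supseteq S_2\supseteq\cdots$ be nonempty finite sets. Suppose $g_\tau(y)\ge0$ and $\sum_{\tau:\,y\in S_\tau}g_\tau(y)\le\Gamma$ for every $y$. Then
\[
\sum_\tau\frac1{|S_\tau|}\sum_{y\in S_\tau}g_\tau(y)\le(1+\ln|S_1|)\,\Gamma.
\]
\end{lemma}

\begin{proof}
Order $S_1$ so that each $S_\tau$ is a prefix. The $i$th element lies only in sets of size at least $i$, so it contributes at most $\Gamma/i$.
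\end{proof}

Set $\mu=1+\ln((42B^2)^2n)$ and $\Gamma=(2\mu)^{82B}=n^{o(1)}$. For a state $\sigma$ that is live in round $\tau$, let $F_\tau(\sigma)$ be the total probability of those round-$\tau$ itineraries from $\sigma$ that fail under the lengths at the \emph{end} of the round. Put $F_\tau(\sigma)=0$ if $\sigma$ is not live. Since lengths only increase, $F_\tau(\sigma)$ bounds the failure probability of a fresh itinerary at every moment of the round.

\begin{lemma}\label{lem:fail}
For every sequence of length increases and every state $\sigma$, we have $\sum_\tau F_\tau(\sigma)\le\Gamma$.
\end{lemma}

\begin{proof}
Let $\sigma=(x,b,w)$. We show by induction on $i$ that the sum is at most $(2\mu)^i$ when $b\le R+iR/2$. Taking $i=82B$ then covers all states.

If $i=0$, the state is final. A failure in round $\tau$ means that it is never live again, so the sum is at most $1$.

Now suppose $\sigma$ is not final. For each round in which it is live, let $S_\tau$ be its set of moves. By a union bound, $F_\tau(\sigma)$ is at most the average over $(y,a)\in S_\tau$ of
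\[
g_\tau(y,a)=\mathbf 1[\loc_{\tau+1}(x,y)>a]+F_\tau(y,b-a+9r,w).
\]
Among the rounds in which $(y,a)$ is a move, the indicator is nonzero at most once. By induction, the second term sums to at most $(2\mu)^{i-1}$. Lemma \ref{lem:harm} gives the bound $\mu(1+(2\mu)^{i-1})\le(2\mu)^i$.
\end{proof}

\section{Exhausting the Short Paths Between Many Pairs}\label{sec:exhaust}

The routine \textsc{Exhaust} receives a graph of maximum degree $3$ with positive edge lengths and with ranks in $\{1,\dots,O(\log n)\}$. It also receives a threshold $D$ and at most $k$ \emph{active} pairs. It repeatedly \emph{proposes} an active pair and a walk joining it. After each proposal the caller may query the walk as in Theorem \ref{thm:bgs}(3), increase edge lengths, and deactivate the pair.

\begin{theorem}\label{thm:exhaust}
Let $A\le\poly(n)$ be the total number of proposals and length increases. The following hold, even if the caller is adaptive.
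\begin{enumerate}
\item Each proposed walk has current length at most $(1+34\eta)D$ and uses each edge at most $\beta=n^{o(1)}$ times.
\item With high probability, every pair that is active at termination is at distance more than $D$.
\item The running time, excluding the caller's queries, is $(n+k+A)\,n^{1-\eta/20+o(1)}$.
\end{enumerate}
\end{theorem}

We begin by rounding. Put $D'=(B+1)n$ and replace each length $\ell(e)$ by $\min\{3D',\lceil Bn\,\ell(e)/D\rceil\}$. A simple path of length at most $D$ gets length at most $D'$. A walk of new length at most $(1+32\eta)D'$ had length at most $(1+32\eta)(1+\eta)D\le(1+34\eta)D$. From now on we use the new lengths, write $D$ for $D'$, and aim for walks of length at most $(1+32\eta)D$. A path is \emph{short} if it joins an active pair and has length at most $D$.

The algorithm has one \emph{stage} for each power of two $r\le\eta D$, in increasing order from $r=1$. It maintains an induced subgraph $H$ with the following invariant:
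\begin{quote}
At the start of stage $r$, the graph $H$ satisfies \eqref{eq:small} and contains every short path.
\end{quote}
For $r=1$ this holds with $H$ the whole graph. All distances below are taken in $H$, and pairs with an endpoint outside $H$ are ignored.

Call $v$ \emph{crowded} if $|\Ball(v,r)|\ge\alpha$ at the end of stage $r$. We will ensure that no short path then contains a crowded vertex. Deleting the crowded vertices from $H$ establishes the invariant for stage $2r$. A stage consists of
\[
T=\big\lceil 200B\,\mu\,\Gamma\,n^{\eta/40}\big\rceil
\]
rounds in the sense of Section \ref{sec:sample}. What happens in a round depends on the ratio $D/r$.

In both cases we perform \emph{batches} of $\Lambda=\Theta(\log n)$ independent, identically distributed trials. Lengths do not change during a batch. By Chernoff bounds conditioned on the past and a union bound, we may assume:
\begin{quote}
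$(*)$ Whenever at least half the trials of a batch fail, the failure probability of a trial in that batch is at least $1/4$.
\end{quote}

\subsection{Large Radii}

Suppose $D\le40B^2r$. Here both endpoints of a pair travel by itineraries to a random meeting point, in the spirit of \cite{VB81}.

For a pair $(s,t)$, let $S_\tau$ be the set of triples $(w,b_1,b_2)$ in which $w$ is an anchor, $b_1$ and $b_2$ are nonnegative multiples of $r$, and
\[
\est_\tau(s,w)\le b_1,\qquad \est_\tau(t,w)\le b_2,\qquad b_1+b_2\le D+4r.
\]
These sets shrink with $\tau$ and lie in a fixed set of at most $(42B^2)^2n$ candidates. For a triple in $S_\tau$, the states $(s,b_1+8r,w)$ and $(t,b_2+8r,w)$ are live by \eqref{eq:est}.

In each round every pair gets one turn, in which we repeat the following while it is active.
\begin{enumerate}
\item Draw $\Theta(\Lambda n/\alpha)$ uniform candidates and keep the first $\Lambda$ that lie in $S_\tau$. If there are fewer than $\Lambda$, end the turn.
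\item For each triple kept, sample and test an itinerary from each of its two states. The trial succeeds if both pass.
\item If some trial succeeds, propose the resulting $s$--$t$ walk. Otherwise end the turn.
\end{enumerate}
The constant in step 1 is chosen so that, with high probability, this step finds $\Lambda$ triples whenever $|S_\tau|\ge\alpha$. By Lemma \ref{lem:itin} and $r\le\eta D$, a proposed walk has length at most $(D+20r)/(1-9\eta)\le(1+32\eta)D$.

\begin{lemma}\label{lem:near}
With high probability, no short path contains a crowded vertex at the end of the stage.
\end{lemma}

\begin{proof}
Suppose a short $s$--$t$ path contains a crowded vertex $v$. In every round, each $w\in\Ball_{T+1}(v,r)$ was an anchor with $\dist_\tau(s,w)+\dist_\tau(t,w)\le D+2r$. Rounding the two distances up to multiples of $r$ gives a triple of $S_\tau$. Hence $|S_\tau|\ge\alpha$ in every round.

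Each turn of the pair therefore ended with a batch in which all trials failed. By $(*)$, the average of
\[
F_\tau(s,b_1+8r,w)+F_\tau(t,b_2+8r,w)
\]
over $S_\tau$ is at least $1/4$ in every round. Lemmas \ref{lem:harm} and \ref{lem:fail} give $T/4\le2\mu\Gamma$, contradicting the choice of $T$.
\end{proof}

\subsection{Small Radii}

Now suppose $D>40B^2r$. An itinerary cannot cover the whole distance, but we can afford a detour of length $O(Br)$. Both endpoints travel to a small-diameter set of anchors using Theorem \ref{thm:bgs}, and itineraries join the two points of arrival. These sets play a role similar to the cores of \cite{BGS21}.

Let $X_\tau(v,\rho)$ be the set of anchors of round $\tau$ in $\Ball_\tau(v,\rho)$. For each center $z$, choose $j\in\{1,\dots,40B\}$ such that
\[
|X_\tau(z,(8j+4)r)|\le n^{\eta/40}\,|X_\tau(z,(8j-4)r)|.
\]
Such a $j$ exists because the $40B$ ratios multiply to at most $n$. Put $U=X_\tau(z,(8j-4)r)$. Every anchor $v$ assigned to $z$ is within $4r$ of $z$, so
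\begin{equation}\label{eq:dom}
U\subseteq X_\tau(v,8jr)\qquad\text{and}\qquad |X_\tau(v,8jr)|\le n^{\eta/40}|U|.
\end{equation}
In particular, $(v,8jr,w)$ is live for every $w\in U$.

A round processes the centers one at a time. For center $z$, let $Z$ initially be the set of anchors assigned to $z$. Add to $H$ a temporary source $o$, joined to each vertex of $Z$ by an edge of length $2D$ and rank $0$. Build the structure of Theorem \ref{thm:bgs} on this graph with $\eta'=\eta/11$, and pass all length increases to it while $z$ is being processed.

For each pair $(s,t)$ in turn, repeat the following while the pair is active and $\tilde d(s)+\tilde d(t)\le5(1+\eta')D$.
\begin{enumerate}
\item The walks from $o$ to $s$ and to $t$ have total length at most $5(1+\eta')^2D\le(5+\eta)D$. So each uses exactly one edge at $o$. Find these edges $ox$ and $oy$ by queries of rank $0$.
\item Draw $\Lambda$ uniform vertices $w\in U$. For each, sample and test itineraries from $(x,8jr,w)$ and from $(y,8jr,w)$.
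\item If both pass for some $w$, propose the walk $s\to x\to w\to y\to t$.
\item Otherwise, one of $x$ and $y$ failed at least half of its tests. Remove that vertex from $Z$ and delete its edge to $o$.
\end{enumerate}
The parts $s\to x$ and $y\to t$ have total length at most $(1+\eta)D$. Also $8jr\le320Br<8\eta D$. A proposed walk thus has length at most $(1+\eta)D+16\eta D/(1-9\eta)\le(1+32\eta)D$.

\begin{lemma}\label{lem:far}
With high probability, no short path contains a crowded vertex at the end of the stage.
\end{lemma}

\begin{proof}
Suppose a short $s$--$t$ path contains a crowded vertex $v$. In every round, $v$ was an anchor and so started in some set $Z$. As long as $v\in Z$, we have $\dist(o,s)+\dist(o,t)\le5D$, and the loop for $(s,t)$ cannot end. So $v$ was removed in every round.

Let $j_\tau$ and $U_\tau$ belong to the center of $v$ in round $\tau$. By $(*)$ and \eqref{eq:dom},
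\begin{align*}
\frac T4&\le\sum_\tau\frac1{|U_\tau|}\sum_{w\in U_\tau}F_\tau(v,8j_\tau r,w)\\
&\le n^{\eta/40}\sum_{j=1}^{40B}\sum_\tau\frac1{|X_\tau(v,8jr)|}\sum_{w\in X_\tau(v,8jr)}F_\tau(v,8jr,w).
\end{align*}
For fixed $j$, the sets $X_\tau(v,8jr)$ shrink with $\tau$ and contain $v$. By Lemmas \ref{lem:harm} and \ref{lem:fail}, the right side is at most $40B\mu\Gamma n^{\eta/40}\le T/5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exhaust}]
Lemmas \ref{lem:near} and \ref{lem:far} maintain the invariant. After the last stage, balls of radius $\eta D/2$ in $H$ have fewer than $\alpha$ vertices. As in Lemma \ref{lem:local}, balls of radius $D$ then have $O(n^{1/5})$ vertices. We finish each pair by running Dijkstra's algorithm to radius $D$ and proposing the path found, until the pair is inactive or there is no such path. This proves part 2.

The length bounds in part 1 were shown above. Each walk consists of at most two walks from Theorem \ref{thm:bgs} and $O(B)$ explicit simple paths, which bounds the multiplicities. We sort the explicit edges by rank to answer the caller's queries.

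It remains to bound the time for one of the $O(\log n)$ stages. Computing centers costs $\Ot(Tn^2/\alpha)$.
\begin{itemize}
\item For a large radius, each repetition makes a proposal or ends a turn. So there are at most $A+kT$ repetitions, each costing $\Ot(nT/\alpha)$.
\item For a small radius, each of the at most $Tn/\alpha$ centers costs $n^{1+o(1)}+O(k)$. Each repetition makes a proposal or removes a vertex. The sets $Z$ of a round are disjoint, so there are at most $A+nT$ repetitions, each costing $n^{1/5+o(1)}T$.
\end{itemize}
The total is at most $(n+k+A)n^{1+o(1)}T^2/\alpha=(n+k+A)n^{1-\eta/20+o(1)}$.
\end{proof}

\section{Algorithm for Maximum Concurrent Flow}\label{sec:outer}

For now, suppose the demands have been scaled so that $\theta^*\le1$. The algorithm has $N=\lceil\eta^{-2}\ln m\rceil$ phases, and routes all demands once in each phase.

Let $L(e)$ be the total flow sent through $e$ so far, counted with multiplicity and divided by $u(e)$. Walks may be too long for us to update $L$ exactly, so we keep an estimate $x(e)$, initially $0$. Let $\bar u(e)$ be $u(e)$ rounded up to a power of two, and give $e$ the rank $1+\log_2\bar u(e)$. Set $K=C\beta N\log m=m^{o(1)}$ for a large constant $C$. A phase proceeds as follows.

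\begin{enumerate}
\item Set $\varphi=\frac\eta m\sum_e\exp(\eta\lfloor x(e)\rfloor)$. Keep $\varphi$ fixed during the phase, and maintain the lengths
\[
\ell(e)=\frac{\exp(\eta\lfloor x(e)\rfloor)+\varphi}{u(e)}.
\]
Activate all pairs. Let $D_0$ be the least edge length, and $D_j=(1+\eta)^jD_0$.
\item For $j=1,2,\dots$, while some pair is active, call \textsc{Exhaust} with threshold $D_j$. Handle a proposal of a walk $P$ for pair $i$ as follows.
\begin{enumerate}
\item Send $a$ units along $P$, where $a$ is the smaller of $\varphi/(2KD_j)$ and the demand of pair $i$ not yet routed in this phase. Deactivate the pair if its demand is now met.
\item Draw $\xi$ uniformly from $(0,1]$. Use a rank query to list the occurrences on $P$ of edges with $\bar u(e)\le Ka/\xi$. For each occurrence, add $\bar u(e)/(Ku(e))$ to $x(e)$.
\end{enumerate}
\end{enumerate}
The output is the total flow divided by $N$.

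\begin{lemma}\label{lem:track}
With high probability, $|x(e)-L(e)|\le1$ for every edge $e$, at all times when $L(e)\le3N$.
\end{lemma}

\begin{proof}
An edge of $P$ satisfies $\varphi/u(e)\le\ell(e)\le2D_j$, so $Ka\le u(e)$. It is therefore listed with probability exactly $Ka/\bar u(e)$. The walk is fixed before $\xi$ is drawn, so the conditional mean of the increment $\Delta x(e)$ is $\Delta L(e)$.

Both increments lie in $[0,b]$ for $b=2\beta/K$, and the conditional variance of $\Delta x(e)$ is at most $b\,\Delta L(e)$. Stop the martingale $x(e)-L(e)$ before $L(e)$ would exceed $3N$. Its total conditional variance is then at most $3Nb$. By Freedman's inequality \cite{Fre75}, it ever leaves $[-1,1]$ with probability at most $2\exp(-1/(6Nb+b))=m^{-\Omega(C)}$.
\end{proof}

Condition on this event and on the success of all calls to \textsc{Exhaust}. At any moment of a phase, put $\pi_i=D_{j-1}$, where $j$ is the last call of this phase in which pair $i$ received flow. Put $\pi_i=0$ if there is no such call. Then $(\ell,\pi)$ is a dual solution, by Theorem \ref{thm:exhaust}(2) for $j\ge2$ and by the choice of $D_0$ for $j=1$.

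\begin{lemma}\label{lem:mwu}
Let $\rho^*$ be the largest value of these dual solutions at the ends of the phases. The output flow has congestion at most $(1+O(\eta))\rho^*+\eta$. The running time is $(m+k)m^{1-\eta/20+o(1)}$.
\end{lemma}

\begin{proof}
Let $W=\sum_e\exp(\eta L(e))$. As long as all loads are at most $3N$, Lemma \ref{lem:track} gives
\[
\frac{\exp(\eta L(e))}{u(e)}\le\exp(2\eta)\,\ell(e),\qquad \sum_eu(e)\ell(e)\le(1+\eta)\exp(\eta)\,W.
\]
Since $\Delta L(e)\le1$, sending $a$ units along $P$ in call $j$ raises $W$ by at most
\[
\eta\exp(\eta)\sum_e\exp(\eta L(e))\Delta L(e)\le\eta\exp(3\eta)\,a\,\ell(P)\le(1+O(\eta))\,\eta\,aD_{j-1}.
\]
Consider any moment of a phase. Let $W_0$ be the potential at the start of the phase, and let $\rho\le\theta^*\le1$ be the current dual value. Summing over the proposals of the phase so far,
\begin{equation}\label{eq:cost}
\sum aD_{j-1}\le\sum_id_i\pi_i=\rho\sum_eu(e)\ell(e)\le(1+O(\eta))\rho W.
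\end{equation}
Hence $W-W_0\le(1+O(\eta))\eta\rho W$, and so $\ln(W/W_0)\le(1+O(\eta))\eta\rho\le2\eta$.

It follows that $L(e)\le\eta^{-1}\ln m+2N\le3N-1$. The loads are thus still at most $3N$ after the next proposal, and by induction the estimates above hold throughout. At the end,
\[
\eta L(e)\le\ln W\le\ln m+(1+O(\eta))\eta N\rho^*.
\]
Dividing by $\eta N$ gives the congestion bound.

For the running time, at most $k$ proposals of a phase complete a pair's demand. Every other proposal has $aD_{j-1}\ge\varphi/(4K)$. The right side of \eqref{eq:cost} is $O(W_0)=O(m\varphi/\eta)$, so a phase has $k+O(Km/\eta)$ proposals.

Each occurrence listed in step 2(b) adds at least $1/K$ to some $x(e)\le3N+1$. So $O(KNm)$ occurrences are listed in total, and there are $O(Nm)$ length increases. All lengths lie in the range $m^{\pm O(1/\eta)}$, so for fixed $\eta$ a phase makes $O(\log m)$ calls. Theorem \ref{thm:exhaust} now gives the time bound.
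\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Scale the demands to have sum $1$, which ensures $\theta^*\le1$, and run the algorithm. If $\rho^*<1/3$, Lemma \ref{lem:mwu} shows that $\theta^*\le1/2$. In that case double the demands and start again. After $O(\log m)$ runs we have $\rho^*\ge1/3$, and the congestion is within a factor $1+O(\eta)$ of the dual value $\rho^*$. Taking $B=\lceil C'/\epsilon\rceil$ for a large absolute constant $C'$ gives the stated accuracy and running time.

To keep the walks accessible, log every write to memory with a time stamp. A proposed walk can then be listed later, by running the query of largest rank on the memory as it was at the time of the proposal. This costs one binary search per read.
\end{proof}

\section{Alternative Algorithm for Dense Graphs}\label{sec:dense}

Our second algorithm follows the gradient method of \cite{She13,KLOS14}, with a potential chosen so that its gradient is a matrix product. Exponentials and rectangular products have been used in a similar way for distances \cite{Zwi02,EN22}.

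Merge parallel edges, and merge the pairs with a common source into one commodity. This does not change $\theta^*$, and leaves demand vectors $b=(b_1,\dots,b_k)$ with $k\le n^a$. Let $\opt(b)$ be the minimum congestion of routing $b$. Write $\out(f_i)$ for the vector of net outflows of $f_i$, and $u(\partial S)$ for the capacity of the cut $S$.

\begin{theorem}[\cite{RST14,Pen16}]\label{thm:rst}
In time $\Ot(m)$ one can compute, with high probability, a laminar family $\mathcal S$ of proper vertex subsets with the following properties. It has depth $O(\log n)$ and contains all singletons. For some $\kappa=\poly(\log n)$ and all multicommodity demands $b$,
\[
\|b\|\le\opt(b)\le\kappa\|b\|,\qquad\text{where }\ \|b\|=\max_{S\in\mathcal S}\frac{\sum_i|b_i(S)|}{u(\partial S)}.
\]
\end{theorem}

Fix $b$ with $\|b\|\le1$, and let $\err_S(f)=\sum_i|(b_i-\out(f_i))(S)|/u(\partial S)$. If $f$ has congestion at most $1$, then $\err_S(f)\le2$.

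\begin{lemma}\label{lem:grad}
Let $\gamma\in(0,1)$, and let $q$ be a distribution on $\mathcal S$ with all $q_S\ge\exp(-O(\gamma^{-1}\log n))$. In time $n^{\omega(a)+o(1)}\poly(\gamma^{-1})$ we can either conclude that $\opt(b)>1$, or find a flow $f$ of congestion at most $1$ with $\sum_Sq_S\err_S(f)\le\gamma$. We obtain $\out(f)$ explicitly, and any $f_i(e)$ can be read in time $\poly(\gamma^{-1}\log n)$.
\end{lemma}

\begin{proof}
Put $w_S=q_S/u(\partial S)$. For an edge $e=(x,y)$, let $t_e$ be the sum of $w_S$ over the sets separating $x$ from $y$, rounded up to a power of two. Then $\sum_eu(e)t_e\le2$. For $z\in\mathbb R^{\mathcal S\times[k]}$ define
\[
\phi_i(v)=\sum_{S\ni v}w_Sz_{S,i},\qquad \Delta_{e,i}=\frac{\phi_i(x)-\phi_i(y)}{t_e}.
\]
Note that $|\Delta_{e,i}|\le\|z\|_\infty$. Consider the potential and the flow
\[
\Psi(z)=\sum_i\langle\phi_i,b_i\rangle-\sum_eu(e)t_e\ln\sum_i2\cosh\Delta_{e,i},\qquad
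f_i(e)=\frac{u(e)\sinh\Delta_{e,i}}{\sum_{i'}\cosh\Delta_{e,i'}}.
\]
The flow has congestion at most $1$. Differentiating gives $\partial\Psi/\partial z_{S,i}=w_S(b_i-\out(f_i))(S)$, so $\|\nabla\Psi\|_1=\sum_Sq_S\err_S(f)$.

Along a direction of $\ell_\infty$ norm $1$, the second derivative of each logarithm is the variance of a quantity in $[-1,1]$. So the second derivative of $\Psi$ is at least $-2$. Start at $z=0$, and add $\frac\gamma2\operatorname{sign}(\nabla\Psi)$ to $z$ as long as $\|\nabla\Psi\|_1>\gamma$. Each step raises $\Psi$ by at least $\gamma^2/4$, and $\Psi(0)\ge-2\ln(2k)$.

If $b$ can be routed with congestion $1$, then $\sum_i\langle\phi_i,b_i\rangle\le\sum_eu(e)t_e\max_i|\Delta_{e,i}|$, so $\Psi\le0$ everywhere. Hence either we stop within $8\gamma^{-2}\ln(2k)$ steps, or $\opt(b)>1$. Throughout, $\|z\|_\infty=O(\gamma^{-1}\log n)$.

It remains to compute $\out(f)$ without listing $f$. There are $O(\gamma^{-1}\log n)$ distinct values $t_e$, and we treat each value $t$ separately. No set with $w_S>t$ separates the ends of an edge with $t_e=t$. Define $n\times k$ matrices
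\[
P_{vi}=\exp\Big(\frac1t\sum_{S\ni v,\ w_S\le t}w_Sz_{S,i}\Big),\qquad Q_{vi}=\frac1{P_{vi}}.
\]
For an edge $e=(x,y)$ with $t_e=t$ we have $\exp(\Delta_{e,i})=P_{xi}Q_{yi}$. Let $M$ be the symmetric matrix with $M_{xy}=u(e)/(PQ^T+QP^T)_{xy}$ on these edges and $0$ elsewhere. Then $f_i(e)=M_{xy}(P_{xi}Q_{yi}-Q_{xi}P_{yi})$, and these edges contribute
\[
P_{xi}(MQ)_{xi}-Q_{xi}(MP)_{xi}
\]
to the outflow of commodity $i$ at $x$. This takes one product of shape $n\times k\times n$ and two of shape $n\times n\times k$. Both shapes have exponent at most $\omega(a)$. All remaining work is $\Ot(n^2)$ arithmetic operations.

Since $\mathcal S$ has depth $O(\log n)$, we have $|\ln P_{vi}|=O(\gamma^{-1}\log^2n)$. So fixed-point arithmetic with $\poly(\gamma^{-1}\log n)$ bits makes the rounding errors smaller than any desired power of $\gamma/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
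Assume $\epsilon\le1/2$ and put $\gamma=\epsilon/(4\kappa)$. Give every $S\in\mathcal S$ weight $1$. Apply Lemma \ref{lem:grad} $I=\lceil\gamma^{-1}\ln|\mathcal S|\rceil$ times, with $q$ proportional to the weights. After each application, multiply the weight of $S$ by $1+\err_S(f)$.

The total weight grows by a factor of at most $1+\gamma$ each time. Since $\ln(1+x)\ge x/2$ on $[0,2]$, the errors of any one set sum to at most $2(\ln|\mathcal S|+\gamma I)\le4\gamma I$. By convexity, the average flow leaves residual demands $b'$ with $\opt(b')\le4\gamma\kappa=\epsilon$.

By scaling, for any $\theta\ge\|b\|$ we can either conclude that $\opt(b)>\theta$, or find a flow of congestion at most $\theta$ whose residual demands have $\opt(b')\le\epsilon\theta$. Try $\theta=(1+\epsilon)^j\|b\|$ for $j=0,1,\dots$ until we obtain a flow. At that point $\theta\le(1+\epsilon)\theta^*$.

Now apply the same procedure to the successive residuals, with bounds $\epsilon\theta,\epsilon^2\theta,\dots$. Routing on a spanning tree loses at most a factor $\sum_eu(e)$ over the optimum. So after $O(\log m)$ steps, a spanning tree routes what remains with congestion at most $\epsilon\theta$. The total congestion is at most $\theta/(1-\epsilon)+\epsilon\theta$. Rescaling $\epsilon$ completes the proof.
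\end{proof}

\section{Conditional Lower Bound}\label{sec:lower}

Consider an undirected graph with vertex layers $V_0,\dots,V_h$, where the edge set $E_l$ joins $V_{l-1}$ to $V_l$ for $1\le l\le h$. Let $E_0\subseteq V_0\times V_h$ be a set of pairs. A pair is \emph{close} if its distance is $h$. By parity, every other pair has distance at least $h+2$.

Detecting a close pair is a known hard problem \cite{LVW18,DJVW22}. One close pair has almost no effect on the value of a flow instance. We show that dual solutions nevertheless tell us how to reweight the instance until the close pair matters.

\begin{lemma}\label{lem:reduce}
Fix $h$, and let $m\ge\sum_{l=0}^h|E_l|$. We can decide whether a close pair exists in time $\Ot(m)$ plus $O(\log m)$ computations of dual solutions with accuracy $\epsilon_0=1/(6h+10)$. Each instance has $O(m)$ edges and $O(|E_0|)$ commodities.
\end{lemma}

\begin{proof}
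We may assume that every $E_l$ is nonempty. We maintain weights $p$ that form a probability distribution on each of $E_0,\dots,E_h$ and are positive multiples of $m^{-2}$.

\emph{The instance.} Give each edge $e$ of the layered graph capacity $p_e$. Add two vertices $X,Y$ and an edge $XY$ of capacity $2$. For each pair $i=(s,t)\in E_0$, add a commodity $(s,t)$ of demand $2p_i$ and a new vertex $c_i$. For each $x\in\{s,t\}$, also add the following \emph{gadget}:
\begin{itemize}
\item an edge $xc_i$ of capacity $2p_i$;
\item edges $xX$ and $c_iY$, each of capacity $p_i$;
\item commodities $(x,Y)$ and $(c_i,X)$, each of demand $p_i$.
\end{itemize}
Multiplying by $m^2$ makes all numbers integral. Components without terminals are omitted, and their edges get dual length $0$. Put $\zeta=1/(6h+11)$.

\emph{If no pair is close, the dual value is large.} Give the layered edges length $1$ and the new edges length $(h+2)/2$. A path for any commodity either uses two new edges or joins a pair of $E_0$ inside the layered graph. So every commodity has distance at least $h+2$. The total demand is $6$, and the new edges have total capacity $10$. Hence
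\[
\theta^*\ge\frac{6(h+2)}{h+5(h+2)}=1+2\epsilon_0.
\]
The dual solution that we obtain then has value at least $(1+2\epsilon_0)/(1+\epsilon_0)=1+\zeta$. If we ever see a smaller value, we report that a close pair exists.

\emph{A large dual value gives a cheap cover.} Otherwise, normalize the dual solution so that $\sum u\ell=1$, and let $g=\ell(XY)\le1/2$. The two commodities of a gadget can both cross by the edge $xc_i$, or both by the edge $XY$. Thus
\[
\dist(x,Y)+\dist(c_i,X)\le\ell(xX)+\ell(c_iY)+2\min\{\ell(xc_i),g\}.
\]
So the gadget contributes at most $-2p_i(\ell(xc_i)-g)^+$ to $\sum d\pi-\sum u\ell$. Also $\pi_i\le\ell(sc_i)+\ell(tc_i)$, which gives
\[
\pi_i-(\ell(sc_i)-g)^+-(\ell(tc_i)-g)^+\le\min\{\pi_i,2g\}.
\]
Summing, with $e$ ranging over the layered edges,
\[
\zeta\le2\sum_ip_i\min\{\pi_i,2g\}-2g-\sum_ep_e\ell(e)=2g-2\sum_ip_i(2g-\pi_i)^+-\sum_ep_e\ell(e).
\]
In particular $g>0$. Set $y_e=\ell(e)/(2g)$ for layered edges, and $y_i=(1-\pi_i/(2g))^+$ for pairs. Summed over all $h+1$ classes, $\sum py\le1-\zeta$.

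A close pair, together with a path of $h$ edges joining it, has one element in each class. Call these $h+1$ elements a \emph{witness}. Since $\pi_i$ is at most the length of the path, the values $y$ on a witness sum to at least $1$.

\emph{Reweighting.} Multiply each weight by $1+\zeta y$ and normalize each class. The product of the weights on a fixed witness grows by a factor of at least
\[
(1+\zeta)\exp(-\zeta(1-\zeta))\ge\exp(\zeta^2/2).
\]
Next replace each weight $p$ by $\lceil(1-1/m)pm^2\rceil/m^2$. Each class now has sum at most $1$, and we give the remainder to any one of its elements. For large $m$, the product still grows by a factor of at least $\exp(\zeta^2/4)$.

The product starts at $m^{-2(h+1)}$ or more and never exceeds $1$. So if we reweight more than $8(h+1)\zeta^{-2}\ln m$ times, we may report that no pair is close.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
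Let $j=\lfloor(\epsilon^{-1}-16)/12\rfloor$ and $h=2j+1$. Then $\epsilon\le1/(6h+10)$ and $a\le1-13\epsilon\le j/(j+1)$. We may assume $\delta\le a$. We use the layered construction of \cite{LVW18,DJVW22}, with one extra part that controls the number of pairs.

Suppose we seek a clique with one vertex $x_l$ in each of $h$ parts of size $N$, with indices taken modulo $h$, and one vertex $w$ in a part of size $M=\lceil N^{j/a-j-1}\rceil$. For $0<l<h$, layer $V_l$ consists of all tuples $(w,x_l,\dots,x_{l+j-1})$. Layers $V_0$ and $V_h$ each consist of all tuples $(x_0,\dots,x_{j-1})$, and $E_0$ pairs the two copies of each tuple. For $0\le l<h$, every clique $(w,x_l,\dots,x_{l+j})$ gives an edge between its restrictions to $V_l$ and $V_{l+1}$.

A path of $h$ edges joining a pair assigns consistent values to $w,x_0,\dots,x_{2j}$. Any two indices modulo $2j+1$ lie in a common window of $j+1$ consecutive indices. So a close pair exists exactly when the desired $(2j+2)$-clique does.

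The layered graph has $O(MN^{j+1})=O(N^{j/a})$ edges and $N^j$ pairs. By Lemma \ref{lem:reduce}, the supposed algorithm would decide this clique instance in time $\Ot(MN^{2j+1}\cdot N^{-\delta j/a})$.

Finally, given a graph on $\nu$ vertices, choose $N=\nu^{\Omega(1)}$ with $M,N\le\nu$. Splitting $2j+2$ copies of the vertex set into blocks gives $O(\nu^{2j+2}/(MN^{2j+1}))$ instances of the form above. We would thus detect $(2j+2)$-cliques combinatorially in time $\nu^{2j+2-\Omega(1)}$, contrary to the hypothesis.
\end{proof}

\section{Comments and Open Problems}

Theorem \ref{thm:main} is a statement about fixed $\epsilon$. Its proof absorbs a factor $(\log m)^{O(1/\epsilon)}$, and we have not optimized $c$. For few commodities on sparse graphs, Sherman's $\Ot(mk/\epsilon)$ bound remains the best known.

Theorem \ref{thm:lower} makes essential use of the dual variables $\pi_i$. It does not rule out an almost linear time scheme that returns only the value $\theta^*$, or only an implicit flow. We have not been able to settle whether such a scheme exists.

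\end{document}
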